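\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\def \R {\mathbb R}
\def \C {\mathbb C}
\def \d {\partial}
\def \db {\bar{\partial}}
\def \cL {\mathcal L}
\def \cH {\mathcal H}
\def \cA {\mathcal A}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\re}{Re}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\title{A generic $\d\db$-lemma for locally conformally K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that on every compact locally conformally K\"ahler (LCK) manifold, the $\d\db$-lemma, the Hodge decomposition and the hard Lefschetz theorem hold with coefficients in all complex powers of the weight bundle, apart from a discrete set of exponents. The generic $\d\db$-lemma was previously known for LCK manifolds with potential, and the exceptional set cannot be removed. The proof rests on a Bochner--Kodaira identity in which the torsion is absorbed into a square. As applications, we show that the odd Novikov numbers of an LCK manifold are even, and that every strict LCK manifold has Todd genus zero.
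\end{abstract}

\section{Introduction}

Much of the rigidity of compact K\"ahler manifolds comes from the equality of their Laplacians, which yields the $\d\db$-lemma and the Hodge decomposition. A locally conformally K\"ahler metric satisfies the same identities locally, and it is an old problem to decide what survives globally. The untwisted $\d\db$-lemma fails unless the metric is globally conformally K\"ahler, as Vaisman showed \cite{Vai1}. His conjecture that the failure is always visible in the parity of the Betti numbers was disproved by Oeljeklaus and Toma \cite{OT}. Since an LCK form is a K\"ahler form with values in a flat line bundle, Ornea and Verbitsky \cite{OV09} proposed a $\d\db$-lemma with coefficients in this bundle. Goto \cite{Goto} found counterexamples. Ornea, Verbitsky and Vuletescu \cite{OVV} then proved the lemma for sufficiently general powers of the bundle, assuming that the metric has a potential. To our knowledge, no version of it was known for arbitrary LCK manifolds.

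In this paper we prove the generic lemma on all compact LCK manifolds. One identity resembles a computation of Tong \cite{Tong}. In his Bochner formula for closed $(1,1)$-forms, the terms pairing the torsion with first derivatives are completed to a square. The square involves a different connection, and the curvature is replaced by a tensor $Q$ of the form ``curvature minus torsion squared''. A similar step applies to the K\"ahler Laplacian acting on twisted forms. Here the torsion is the Lee form, and the new connection is just another power of the weight bundle. The torsion-squared remainder carries a coefficient which vanishes when the exponent lies on a certain line in $\C$. Our operators are holomorphic in the exponent, so what we learn on that line extends to almost the whole plane.

\subsection{Background and conventions}

Throughout, $X$ is a compact connected complex manifold of dimension $n\geq 2$. A Hermitian form $\omega$ is \emph{LCK} if
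\[ d\omega=\theta\wedge\omega \]
for a closed real $1$-form $\theta$, the \emph{Lee form}. Wherever $\theta=df$, the form $\tilde\omega=e^{-f}\omega$ is K\"ahler. The Chern torsion of $\omega$ is $T_{ij}^k=\theta_i\delta_j^k-\theta_j\delta_i^k$. We call the metric \emph{strict} if $\theta$ is not exact. A general reference is \cite{OVbook}.

For a number $t\in\C$, called the \emph{weight}, put
\[ d_t=d-t\,\theta\wedge,\qquad \d_t=\d-t\,\theta^{1,0}\wedge,\qquad \db_t=\db-t\,\theta^{0,1}\wedge . \]
Then $d_t$ is a flat connection on the trivial line bundle, and we denote the resulting flat bundle by $\cL_t$. The \emph{weight bundle} is $\cL_1$, and $d_1\omega=0$. Let $\cA^k$ and $\cA^{p,q}$ be the spaces of smooth complex forms. We write $H^k_t$ for the cohomology of $d_t$, and $H^{p,q}_t=H^q(X,\Omega^p\otimes\cL_t)$ for that of $\db_t$. The twisted Bott--Chern groups are
\[ H^{p,q}_{BC,t}=\frac{\{\alpha\in\cA^{p,q}\mid d_t\alpha=0\}}{\d_t\db_t\cA^{p-1,q-1}}. \]
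Norms, the $L^2$ product $(\cdot,\cdot)$ and formal adjoints are taken with respect to $\omega$. Products are linear in the first variable. As usual, $L=\omega\wedge$ and $\Lambda=L^*$.

\subsection{Generic weights}

\begin{Definition}
A statement holds for \emph{generic} $t$ if it holds for all $t$ outside a closed discrete subset of $\C$.
\end{Definition}

The dimension of $H^k_t$ is constant for generic $t$. Its value $b_k(X,\theta)$ is the $k$-th \emph{Novikov number} of the Lee class (see \cite{Far}). Since $H^k_t$ is the cohomology of a local system, this number depends only on the homotopy type of $X$ and on $[\theta]$. Our main theorem is the following.

\begin{Theorem}\label{thm:main}
Let $(X,\omega,\theta)$ be a compact LCK manifold. For generic $t$:
\begin{enumerate}
\item[(1)] A $d_t$-closed $(p,q)$-form which is $d_t$-exact, $\d_t$-exact or $\db_t$-exact is $\d_t\db_t$-exact.
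\item[(2)] The natural maps $H^{p,q}_{BC,t}\to H^{p,q}_t$ and $\bigoplus_{p+q=k}H^{p,q}_{BC,t}\to H^k_t$ are isomorphisms. The numbers $h^{p,q}(\theta)=\dim H^{p,q}_t$ do not depend on $t$, and $h^{p,q}(\theta)=h^{q,p}(\theta)$.
\item[(3)] For $k\leq n$, the map $L^{n-k}:H^k_t\to H^{2n-k}_{t+n-k}$ is an isomorphism.
\end{enumerate}
\end{Theorem}

\begin{Example}
The exceptional set can be infinite. On the Hopf manifold $(\C^n\setminus\{0\})/(z\sim 2z)$, take $\omega=|z|^{-2}\sqrt{-1}\d\db|z|^2$, so that $\theta=-d\log|z|^2$. The function $u=z_1^m/|z|^m$, with $m\geq1$, satisfies $\db_{m/2}u=0$. Hence $d_{m/2}u$ is a nonzero exact form of type $(1,0)$, and (1) fails at every weight $t=m/2$.
\end{Example}

When the metric is strict, part of this cohomology vanishes.

\begin{Theorem}\label{thm:vanishing}
Let $(X,\omega,\theta)$ be a compact strict LCK manifold, and let $E$ be a holomorphic vector bundle with a Nakano semipositive metric. For generic $t$,
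\[ H^q(X,K_X\otimes E\otimes\cL_t)=0\qquad\text{for all } q\geq0. \]
\end{Theorem}

\begin{Corollary}\label{cor:top}
Let $(X,\omega,\theta)$ be a compact LCK manifold.
\begin{enumerate}
\item[(1)] The number $b_k(X,\theta)$ is even for odd $k$, and $b_k(X,\theta)\leq b_{k+2}(X,\theta)$ for $k\leq n-1$.
\item[(2)] If the metric is strict, then $h^{p,q}(\theta)=0$ whenever $p$ or $q$ belongs to $\{0,n\}$.
\item[(3)] If the metric is strict, then $\chi(X,\mathcal O_X)=0$. More generally, $\chi(X,F)=0$ for every line bundle $F$ with a smooth metric of semipositive curvature.
\end{enumerate}
\end{Corollary}

For LCK manifolds with potential, part (1) of Theorem \ref{thm:main} is the result of \cite{OVV}. It is deduced there from the vanishing of all the groups $H^{p,q}_t$ for generic $t$. That route is closed in general, because these groups need not vanish (Example \ref{ex:blowup}). Twisted cohomology has also been computed on particular families, such as Oeljeklaus--Toma and Kato manifolds \cite{IO,IOP}, and a twisted Lefschetz condition at special weights is studied in \cite{AOT}. Theorem \ref{thm:main} needs no potential and no assumption on the periods of $\theta$. It does not locate the exceptional weights, and in particular it asserts nothing at $t=0$ or $t=1$.

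Besides Tong's inequality \eqref{eq:tong}, we borrow the following. Commutation formulas for twisted operators on LCK manifolds go back to Vaisman \cite{Vai2}. Varying a weight in the complex plane and applying analytic Fredholm theory is familiar from Taubes' work on periodic ends \cite{Tau}. The passage from harmonic $(n,q)$-forms to holomorphic forms in Section \ref{sec:strict} is standard for semipositive bundles on K\"ahler manifolds; see for instance \cite{Tak}.

\section{Weights and the K\"ahler identities}

In this section we rewrite the identities of the local K\"ahler metrics $\tilde\omega$ as global identities on $X$. We allow forms with values in a Hermitian holomorphic vector bundle $E$, with Chern connection $\d+\db$ and curvature $\Theta$. The letter $P$ stands for $\d$ or $\db$. Correspondingly, $\theta_P$ stands for $\theta^{1,0}$ or $\theta^{0,1}$. With $e_P=\theta_P\wedge$ we have
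\[ P_t=P-t\,e_P,\qquad (P_t)^*=P^*-\bar t\,e_P^*. \]

\begin{Definition}
On forms of degree $k$, define
\begin{equation}\label{eq:dagger}
P_t^\dagger=P^*+(t+n-k)\,e_P^*=(P_{k-n-\bar t})^*,
\end{equation}
and
\[ \Box^P_t=P_{t-1}P_t^\dagger+P_t^\dagger P_t . \]
In the last term, $P_t^\dagger$ acts on forms of degree $k+1$. We also put $d_t^\dagger=\d_t^\dagger+\db_t^\dagger$.
\end{Definition}

These operators are polynomials in $t$. The next lemma shows that they are the usual operators of $\tilde\omega$, and that they lower the weight by one.

\begin{Lemma}\label{lem:dictionary}
Suppose $\theta=df$ on an open set, and let $\tilde P^*$, $\tilde\Box^P$, $\tilde L$, $\tilde\Lambda$ be the operators of $\tilde\omega=e^{-f}\omega$. Then
\begin{align*}
P(e^{-tf}\alpha)&=e^{-tf}P_t\alpha, & \tilde P^*(e^{-tf}\alpha)&=e^{-(t-1)f}P_t^\dagger\alpha,\\
\tilde L(e^{-tf}\alpha)&=e^{-(t+1)f}L\alpha, & \tilde\Lambda(e^{-tf}\alpha)&=e^{-(t-1)f}\Lambda\alpha .
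\end{align*}
Consequently $\tilde\Box^P(e^{-tf}\alpha)=e^{-(t-1)f}\Box^P_t\alpha$.
\end{Lemma}

\begin{proof}
Only the formula for $\tilde P^*$ needs a computation. On $k$-forms, the $L^2$ product of $\tilde\omega$ is that of $\omega$ with the extra factor $e^{(k-n)f}$. Hence, on $k$-forms,
\[ \tilde P^*=e^{-(k-1-n)f}\,P^*\,e^{(k-n)f}. \]
For $a\in\C$ we have $P^*(e^{af}\alpha)=e^{af}(P^*-a\,e_P^*)\alpha$. Taking $a=k-n-t$ gives the formula.
\end{proof}

\begin{Proposition}\label{prop:identities}
The operators $\Box^P_t$ preserve bidegree and are elliptic, with principal symbol independent of $t$. On $k$-forms,
\begin{equation}\label{eq:adjoint}
(\Box^P_t)^*=\Box^P_{t'},\qquad\text{where } t'=k+1-n-\bar t .
\end{equation}
They satisfy
\begin{equation}\label{eq:BKN}
\Box^{\db}_t=\Box^{\d}_t+[\sqrt{-1}\Theta,\Lambda],\qquad \db_{t-1}\Box^{\db}_t=\Box^{\db}_t\db_t .
\end{equation}
If $E$ is the trivial Hermitian line bundle, write $\Box_t=\Box^{\db}_t=\Box^{\d}_t$. Then
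\begin{gather}
2\Box_t=d_{t-1}d_t^\dagger+d_t^\dagger d_t,\qquad \d_{t-1}\Box_t=\Box_t\d_t,\qquad \d_t^\dagger\db_t=-\db_{t-1}\d_t^\dagger,\label{eq:kahler}\\
\Box_{t+1}L=L\Box_t,\qquad \Box_{t-1}\Lambda=\Lambda\Box_t,\qquad \overline{\Box_t\alpha}=\Box_{\bar t}\bar\alpha .\label{eq:lefschetz}
\end{gather}
\end{Proposition}

\begin{proof}
The operator $\Box^P_t$ differs from $PP^*+P^*P$ by terms of lower order. By \eqref{eq:dagger}, on $k$-forms,
\begin{equation}\label{eq:box}
\Box^P_t=P_{t-1}(P_{t'-1})^*+(P_{t'})^*P_t .
\end{equation}
Taking adjoints exchanges $t$ and $t'$, which proves \eqref{eq:adjoint}. The remaining identities are local. By Lemma \ref{lem:dictionary}, they are the Bochner--Kodaira--Nakano identity and the standard commutation relations for the K\"ahler metric $\tilde\omega$ \cite[Chapters VI, VII]{Dem}.
\end{proof}

\section{Weights and a Bochner--Kodaira identity}

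We now prove Theorem \ref{thm:main}. The operator $\Box_t$ is not self-adjoint in general, and its kernel may contain forms which are not closed. The following identity measures the defect.

\begin{Theorem}\label{thm:bochner}
Let $\alpha$ be an $E$-valued $k$-form, and put
\[ s=\re t-\frac{k+1-n}{2}. \]
Then
\begin{equation}\label{eq:bochner}
\re(\Box^P_t\alpha,\alpha)=\|P_{t-s}\alpha\|^2+\|(P_{t-s-1})^*\alpha\|^2-\frac{s^2}{2}\int_X|\theta|^2|\alpha|^2\,dV .
\end{equation}
In particular, on the line $\ell_k=\{2\re t=k+1-n\}$ we have
\begin{equation}\label{eq:line}
\re(\Box^P_t\alpha,\alpha)=\|P_t\alpha\|^2+\|P_t^\dagger\alpha\|^2 .
\end{equation}
\end{Theorem}

\begin{proof}
We have $t'=t-2s$. Therefore $P_{t'}=P_t+2se_P$ and $(P_{t'-1})^*=(P_{t-1})^*+2se_P^*$. By \eqref{eq:box},
\begin{align*}
\re(\Box^P_t\alpha,\alpha)={}&\|P_t\alpha\|^2+2s\re(P_t\alpha,e_P\alpha)\\
&+\|(P_{t-1})^*\alpha\|^2+2s\re((P_{t-1})^*\alpha,e_P^*\alpha).
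\end{align*}
Completing the square in each line turns the right side into
\[ \|(P_t+se_P)\alpha\|^2+\|((P_{t-1})^*+se_P^*)\alpha\|^2-s^2\left(\|e_P\alpha\|^2+\|e_P^*\alpha\|^2\right). \]
Now $P_t+se_P=P_{t-s}$, and pointwise
\[ |e_P\alpha|^2+|e_P^*\alpha|^2=|\theta_P|^2|\alpha|^2=\tfrac12|\theta|^2|\alpha|^2 . \]
This proves \eqref{eq:bochner}. On $\ell_k$ we have $s=0$ and $t'=t$, so $(P_{t-1})^*=P_t^\dagger$ on $k$-forms.
\end{proof}

\begin{Remark}
Combining \eqref{eq:bochner} for $P=\d$ with \eqref{eq:BKN} gives a formula for $\Box^{\db}_t$ whose term of order zero is
\[ [\sqrt{-1}\Theta,\Lambda]-\tfrac12 s^2|\theta|^2 . \]
This is the counterpart of the tensor $Q$ of \cite{Tong}. We do not have to impose a sign on it, because the negative part disappears on $\ell_k$.
\end{Remark}

To move away from $\ell_k$ we use a standard fact from analytic Fredholm theory.

\begin{Lemma}\label{lem:fredholm}
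Let $A_t$ be a family of second order elliptic operators on a vector bundle over $X$, polynomial in $t\in\C$. There are subspaces $N_t\subset\ker A_t$ with the following properties.
\begin{enumerate}
\item[(1)] $N_t=\ker A_t$ for generic $t$.
\item[(2)] The dimension of $N_t$ is constant. Locally in $t$, the space $N_t$ has a basis which is holomorphic in $t$ with values in the Sobolev space $W^{2,2}$.
\item[(3)] Let $B_t$ be a polynomial family of first order operators. If $B_tN_t=0$ for all $t$ on a line in $\C$, then $B_tN_t=0$ for all $t\in\C$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix $t_0$. Split $W^{2,2}=\ker A_{t_0}\oplus V$ and $L^2=C\oplus\im A_{t_0}$, with $V$ closed and $C$ finite dimensional. The block $V\to\im A_{t_0}$ of $A_t$ is invertible for $t$ near $t_0$. Eliminating it identifies $\ker A_t$, through a holomorphic family of injections, with the kernel of a holomorphic matrix $M(t):\ker A_{t_0}\to C$.

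After holomorphic changes of basis, $M(t)$ is in Smith normal form. Thus its only nonzero entries are diagonal ones, of the form $(t-t_0)^{a}$. Let $N_t$ correspond to the span of the columns which vanish identically. It has a holomorphic basis near $t_0$, and it equals $\ker A_t$ for $t\neq t_0$ close to $t_0$. These local families agree on overlaps by continuity. This proves (1) and (2).

For (3), consider the set of points near which $B_tN_t$ vanishes identically. It is open. By the identity theorem it is also closed, and it contains the given line.
\end{proof}

For the rest of this section $E$ is trivial. Let $\cH^{p,q}_t$ be the kernel of $\Box_t$ on $\cA^{p,q}$, and let $N^{p,q}_t\subset\cH^{p,q}_t$ be given by Lemma \ref{lem:fredholm}.

\begin{Corollary}\label{cor:closed}
For every $t\in\C$, the space $N^{p,q}_t$ is annihilated by $\d_t$, $\db_t$, $\d_t^\dagger$ and $\db_t^\dagger$.
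\end{Corollary}

\begin{proof}
For $t\in\ell_{p+q}$ this follows from \eqref{eq:line}, applied to $P=\d$ and to $P=\db$. Lemma \ref{lem:fredholm}(3) gives the general case.
\end{proof}

We also need a complement to the kernel. Put $I^{p,q}_t=\Box_{t+1}\cA^{p,q}$.

\begin{Definition}
A weight $t$ is \emph{regular} if, for all $p$ and $q$,
\[ \cH^{p,q}_t=N^{p,q}_t,\qquad \cA^{p,q}=\cH^{p,q}_t\oplus I^{p,q}_t,\qquad \d_t\cA^{p-1,q}+\db_t\cA^{p,q-1}\subset I^{p,q}_t . \]
\end{Definition}

\begin{Proposition}\label{prop:regular}
A generic weight is regular.
\end{Proposition}

\begin{proof}
Fix $(p,q)$ with $p+q=k$, drop it from the notation, and put $t^\vee=k-n-\bar t$. By \eqref{eq:adjoint}, the adjoint of $\Box_{t+1}$ is $\Box_{t^\vee}$. Hence $I_t$ is the orthogonal complement of $\cH_{t^\vee}$ in $\cA^{p,q}$. For generic $t$ we have both $\cH_t=N_t$ and $\cH_{t^\vee}=N_{t^\vee}$.

Consider the $L^2$ pairing $N_t\times N_{t^\vee}\to\C$ between spaces of equal dimension. It is conjugate linear in the second variable, and $t^\vee$ is antiholomorphic in $t$. So its determinant in local holomorphic bases is holomorphic in $t$. On the line $2\re t=k-n$ we have $t^\vee=t$, and there the pairing is positive definite. It is therefore nondegenerate for generic $t$. For such $t$ we obtain $\cA^{p,q}=\cH_t\oplus I_t$.

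Finally, \eqref{eq:dagger} gives $P^\dagger_{t^\vee}=(P_t)^*$ on $k$-forms. By Corollary \ref{cor:closed}, $(P_t)^*$ annihilates $N_{t^\vee}$. Thus for generic $t$ the image of $P_t$ is orthogonal to $\cH_{t^\vee}$, and so it lies in $I_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For generic $t$, all the weights $t,t+1,\dots,t+n+2$ are regular. Fix such a $t$. Write $\cH_t$ and $I_t$ for the direct sums over all bidegrees. In this proof $P$ may also be $d$.

We first claim that every $\alpha\in I_t$ can be written as
\begin{equation}\label{eq:solve}
\alpha=\Box_{t+1}\beta,\qquad\beta\in I_{t+1},
\end{equation}
and that $P_t\alpha=0$ then implies $P_{t+1}\beta=0$. To find $\beta$, take any preimage of $\alpha$ and subtract its component in $\cH_{t+1}$. If $\alpha$ has pure type, we can take $\beta$ of the same type. If $P_t\alpha=0$, the commutation relations give
\[ \Box_{t+1}P_{t+1}\beta=P_t\Box_{t+1}\beta=0 . \]
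So $P_{t+1}\beta\in\cH_{t+1}\cap I_{t+1}=0$, which proves the claim.

When $P_t\alpha=0$, equation \eqref{eq:solve} now reads $\alpha=P_tP^\dagger_{t+1}\beta$, up to a factor $\frac12$ if $P=d$. Together with Corollary \ref{cor:closed} and regularity, this gives
\begin{equation}\label{eq:hodge}
\ker P_t=\cH_t\oplus\im P_t\qquad\text{for } P=d,\ \d,\ \db .
\end{equation}

Next let $\alpha\in I^{p,q}_t$ be $d_t$-closed. Since it has pure type, it is annihilated by both $\d_t$ and $\db_t$. The form $\beta$ in \eqref{eq:solve} is then annihilated by $\d_{t+1}$ and $\db_{t+1}$. Applying the claim once more, at the weight $t+1$, we get $\beta=\db_{t+1}\db^\dagger_{t+2}\gamma$ for some form $\gamma$. By \eqref{eq:kahler},
\[ \alpha=\d_t\,\d^\dagger_{t+1}\db_{t+1}\,\db^\dagger_{t+2}\gamma=-\d_t\db_t\,\d^\dagger_{t+1}\db^\dagger_{t+2}\gamma . \]
A form which is $d_t$-exact, $\d_t$-exact or $\db_t$-exact lies in $I_t$. This proves (1). It also shows that
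\[ \cA^{p,q}\cap\ker d_t=\cH^{p,q}_t\oplus\d_t\db_t\cA^{p-1,q-1}. \]

By this and \eqref{eq:hodge}, every class in $H^{p,q}_{BC,t}$, $H^{p,q}_t$ or $H^k_t$ has a unique representative in $\cH_t$. This gives the isomorphisms in (2), with $h^{p,q}(\theta)=\dim N^{p,q}_t$. By \eqref{eq:lefschetz}, conjugation maps $\cH^{p,q}_t$ onto $\cH^{q,p}_{\bar t}$. Hence $h^{p,q}(\theta)=h^{q,p}(\theta)$.

Finally, $L^{n-k}:\cA^k\to\cA^{2n-k}$ is bijective, and $\Box_{t+n-k}L^{n-k}=L^{n-k}\Box_t$. So it restricts to isomorphisms
\begin{equation}\label{eq:HL}
\cH^{p,q}_t\cong\cH^{n-q,n-p}_{t+n-k},\qquad p+q=k\leq n .
\end{equation}
Since \eqref{eq:hodge} holds at the weight $t+n-k$ as well, this proves (3).
\end{proof}

\section{Weights and strict LCK manifolds}\label{sec:strict}

In this section we bring in the assumption that $\theta$ is not exact. It enters through a vanishing lemma of Kobayashi--Wu type \cite{KW}. As in \cite{Tong}, we use Gauduchon's theorem to give a closed $(1,1)$-form constant trace. The positivity of that trace is well known (see \cite{OV24}); much stronger positivity results were obtained recently in \cite{GO,PSY}, but we do not need them.

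\begin{Lemma}\label{lem:sections}
Let $F$ be a holomorphic vector bundle on a compact strict LCK manifold. Then $H^0(X,F\otimes\cL_t)=0$ for all sufficiently negative real $t$.
\end{Lemma}

\begin{proof}
By \cite{Gau} there is a metric $\omega_0=e^\phi\omega$ with $\d\db\omega_0^{n-1}=0$. Let $\Delta=\operatorname{tr}_{\omega_0}\sqrt{-1}\d\db$. The equation $\Delta u=h$ is solvable exactly when $\int_Xh\,\omega_0^n=0$.

Let $f$ be a local primitive of $\theta$, and put $f_0=f+\phi$. Then $\omega_0=e^{f_0}\tilde\omega$, and the Gauduchon condition becomes
\[ -\Delta f_0=(n-1)|\d f_0|^2_{\omega_0}. \]
Both sides are globally defined. The right side has positive mean $c$, because $\theta+d\phi$ is not identically zero. Solve $\Delta u=c+\Delta f_0$ and put $v=u-\phi$. Then
\[ \Delta(v-f)=c>0 . \]

Fix a Hermitian metric on $F$. There is a constant $C$, depending only on its curvature, such that $\Delta\log|\tilde\sigma|^2\geq-C$ for every local nowhere vanishing holomorphic section $\tilde\sigma$. Let $t$ be real, and let $\sigma\not\equiv0$ satisfy $\db_t\sigma=0$. Then $\tilde\sigma=e^{-tf}\sigma$ is holomorphic. At a maximum of the global function
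\[ \log|\sigma|^2-2tv=\log|\tilde\sigma|^2-2t(v-f) \]
we get $0\geq-C-2tc$. Thus $t\geq-C/(2c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
Apply Lemma \ref{lem:fredholm} to $\Box^{\db}_t$ on $E$-valued $(n,q)$-forms, and let $\alpha\in N_t$. If $t\in\ell_{n+q}$, then \eqref{eq:BKN} and \eqref{eq:line} give
\[ 0=\|\d_t\alpha\|^2+\|\d_t^\dagger\alpha\|^2+([\sqrt{-1}\Theta,\Lambda]\alpha,\alpha). \]
The last term is nonnegative, since $E$ is Nakano semipositive and $\alpha$ has type $(n,q)$ \cite[Chapter VII]{Dem}. So $\d_t^\dagger N_t=0$ on $\ell_{n+q}$. By Lemma \ref{lem:fredholm}(3), the same holds for every $t\in\C$.

Write $\alpha\in N_t$ as $\omega^q\wedge\sigma$, where $\sigma$ is an $E$-valued $(n-q,0)$-form. Locally,
\[ e^{-tf}\alpha=\tilde\omega^q\wedge\tilde\sigma,\qquad \tilde\sigma=e^{-(t-q)f}\sigma . \]
The Hodge star $\tilde *$ of $\tilde\omega$ maps this form to a nonzero constant multiple of $\tilde\sigma$, and $\tilde\d^*=-\tilde *\,\db\,\tilde *$. By Lemma \ref{lem:dictionary}, the equation $\d_t^\dagger\alpha=0$ therefore says that $\db\tilde\sigma=0$. Thus $N_t$ injects into $H^0(X,\Omega^{n-q}\otimes E\otimes\cL_{t-q})$. This space is zero for $t\ll0$, by Lemma \ref{lem:sections}. As $\dim N_t$ is constant, $N_t=0$ for all $t$.

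It follows that $\Box^{\db}_t$ is injective on $(n,q)$-forms for generic $t$. By \eqref{eq:adjoint} the same is true of its adjoint. So for generic $t$, the operator $\Box^{\db}_{t+1}$ is bijective on $(n,q)$-forms for all $q$. Given an $(n,q)$-form $\alpha$ with $\db_t\alpha=0$, write $\alpha=\Box^{\db}_{t+1}\beta$. Then $\Box^{\db}_{t+1}\db_{t+1}\beta=0$ by \eqref{eq:BKN}. Hence $\db_{t+1}\beta=0$, and $\alpha=\db_t\db^\dagger_{t+1}\beta$ is exact.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
(1) The parity follows from Theorem \ref{thm:main}(2). For $k\leq n-1$, the operator $L$ is injective on $k$-forms and maps $\cH_t$ into $\cH_{t+1}$. This gives the inequality.

(2) Theorem \ref{thm:vanishing} with $E$ trivial gives $h^{n,q}(\theta)=0$ for all $q$. The other cases follow from Hodge symmetry and \eqref{eq:HL}.

(3) The bundle $\cL_t$ is topologically trivial, so by Riemann--Roch it does not change holomorphic Euler characteristics. Theorem \ref{thm:vanishing} then gives $\chi(X,K_X\otimes F^m)=0$ for all $m\geq0$. This expression is a polynomial in $m$, so it also vanishes at $m=-1$. Serre duality gives $\chi(X,F)=0$.
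\end{proof}

For instance, every strict LCK threefold satisfies $c_1c_2=0$. The vanishing of $h^{0,2}(\theta)$ also bears on deformations. Belgun \cite{Bel} showed that the LCK property is not stable under small deformations. By the next result, this can only happen when the Lee classes on each ray are isolated. The argument is that of Kodaira and Spencer, adapted to LCK metrics in \cite{Goto}.

\begin{Corollary}
Let $(X,\omega,\theta)$ be a compact strict LCK manifold. Suppose the set of $t>0$ for which $t[\theta]$ is the Lee class of an LCK metric has an accumulation point in $\R$. Then every sufficiently small deformation of $X$ admits an LCK metric.
\end{Corollary}

\begin{proof}
By Corollary \ref{cor:top}(2), we can choose such a $t$ with $H^{0,2}_t=0$. After a conformal change, we have a Hermitian form $\omega'$ with $d_t\omega'=0$. Regard the deformation as a smooth family of complex structures $J_r$ on the underlying manifold.

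The $(0,2)$-part $\eta_r$ of $\omega'$ with respect to $J_r$ is $\db_t$-closed, and it tends to zero smoothly as $r\to0$. The ordinary Dolbeault Laplacian of $\cL_t$ on $(0,2)$-forms is invertible at $r=0$, hence uniformly invertible for small $r$. So $\eta_r=\db_t\beta_r$ for $(0,1)$-forms $\beta_r$ tending to zero in $C^1$. The real form $\omega'-d_t(\beta_r+\bar\beta_r)$ is $d_t$-closed and of type $(1,1)$ for $J_r$. It is positive for small $r$.
\end{proof}

Theorem \ref{thm:main} also lets us apply Tong's original formula to twisted classes. Put $Q_{i\bar jk\bar l}=R_{i\bar jk\bar l}-g^{p\bar q}T_{kp\bar j}\overline{T_{lq\bar i}}$, where $R$ is the Chern curvature. A metric is \emph{$Q$-nonnegative} if
\[ \sum_{k,m}Q_{m\bar mk\bar k}(\lambda_k^2-\lambda_k\lambda_m)\geq0 \]
in every unitary frame and for all real $\lambda_1,\dots,\lambda_n$. For such a metric, \cite[Theorem 3.1]{Tong} gives the pointwise inequality
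\begin{equation}\label{eq:tong}
g^{i\bar j}\d_i\d_{\bar j}|\rho|^2\geq2|\nabla^+\rho|^2
\end{equation}
for every local real closed $(1,1)$-form $\rho$ of constant trace. Here $\nabla^+$ is the Bismut connection.

\begin{Proposition}
If a strict LCK metric on $X$ is $Q$-nonnegative, then $b_2(X,\theta)=0$.
\end{Proposition}

\begin{proof}
By Corollary \ref{cor:top}(2), it suffices to show that $h^{1,1}(\theta)=0$. Suppose not. Let $t$ be purely imaginary, with $t$ and $t-1$ regular, and take $0\neq\alpha\in\cH^{1,1}_t$. Then $d_t\alpha=0$, and $\Lambda\alpha\in\cH^{0,0}_{t-1}=0$.

Locally, the real and imaginary parts of $e^{-tf}\alpha$ are closed and trace free, and $|e^{-tf}\alpha|=|\alpha|$. By \eqref{eq:tong} and the maximum principle, $|\alpha|$ is constant and $e^{-tf}\alpha$ is $\nabla^+$-parallel. Fix a loop on which $\theta$ has a period $a\neq0$. Then $e^{-ta}$ is an eigenvalue of the holonomy of $\nabla^+$ on $(1,1)$-forms along this loop. There are only finitely many eigenvalues, while $e^{-ta}$ takes uncountably many values as $t$ varies. This is a contradiction.
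\end{proof}

\begin{Example}\label{ex:blowup}
The blow-up of a Hopf manifold at a point is LCK, by the theorem of Tricerri and Vuletescu (see \cite{OVbook}). It is diffeomorphic to $(S^1\times S^{2n-1})\#\overline{\C\mathbb P^n}$. The twisted cohomology of the first summand vanishes for generic $t$, so $b_{2p}(X,\theta)=1$ for $1\leq p\leq n-1$. By Hodge symmetry, $h^{p,p}(\theta)=1$ in this range. Thus the vanishing in Corollary \ref{cor:top}(2) does not extend to the interior of the Hodge diamond.
\end{Example}

\begin{Example}
For $n\geq4$, let
\[ M=(S^1\times S^{2n-1})\,\#\,(S^2\times S^{2n-2})\,\#\,(S^3\times S^{2n-3}). \]
This manifold is stably parallelizable and has Euler characteristic zero, so it is parallelizable. Since $b_1(M)=1$, it carries a locally conformally symplectic structure by \cite{EM}. On the other hand, the third Novikov number of every class in $H^1(M,\R)$ equals $1$. By Corollary \ref{cor:top}(1), no compact LCK manifold is homotopy equivalent to $M$.
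\end{Example}

\end{document}
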